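\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Hyp}{\mathcal{H}^{hyp}}
\newcommand{\fg}{\mathfrak{g}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\title[Lyapunov exponents on hyperelliptic components]{Non-vanishing of Lyapunov exponents on hyperelliptic components of strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kontsevich--Zorich cocycle has no zero Lyapunov exponent for any ergodic $SL_2(\R)$-invariant probability measure on a hyperelliptic component of a stratum of abelian differentials, in any genus. We deduce this from a structure theorem for the monodromy of orbit closures in these components. The same theorem shows that the endomorphism algebra of the very general Jacobian over such an orbit closure is a product of totally real fields. The proof combines an intersection identity for families of hyperelliptic curves with a computation of the second fundamental form of the Hodge bundle along Teichm\"uller discs.
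\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims. The first is to restrict the monodromy of the Hodge bundle over the $GL_2^+(\R)$-orbit closures contained in the hyperelliptic components $\Hyp(2g-2)$ and $\Hyp(g-1,g-1)$. The second is to deduce that none of these orbit closures has a zero Lyapunov exponent.

Let $\mu$ be an ergodic $SL_2(\R)$-invariant probability measure on a stratum of translation surfaces of genus $g\geq 2$ and area one. Parallel transport of real cohomology along the Teichm\"uller flow defines the Kontsevich--Zorich cocycle. Its Lyapunov exponents are $\pm\lambda_1,\dots,\pm\lambda_g$, with
$$1=\lambda_1\geq\lambda_2\geq\dots\geq\lambda_g\geq 0 .$$
For the Masur--Veech measures, Forni \cite{fo1} proved that $\lambda_g>0$, and Avila and Viana \cite{av} proved that the exponents are distinct. For other measures $\lambda_g$ can vanish (see \cite{fmz}), and it is an open problem to determine where this happens. Filip \cite{fi2} showed that the number of zero exponents is dictated by the monodromy group. His theorem does not say which groups occur in a given stratum.

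In genus $2$ there are no zero exponents, by Bainbridge \cite{ba}. In genus $3$ they occur only for the Eierlegende Wollmilchsau, by Aulicino, Benirschke and Norton \cite{abn}, who completed the work begun in \cite{au}. In higher genus the main tool is Forni's criterion \cite{fo2}, which requires a periodic direction whose core curves span a Lagrangian subspace. To our knowledge, no component of a stratum of genus $g\geq4$ was known to be free of zero exponents for all invariant measures.

We settle the problem for all hyperelliptic components.

\begin{theorem}\label{thmA}
(See Theorem \ref{main}.) Let $g\geq2$. Every ergodic $SL_2(\R)$-invariant probability measure on $\Hyp(2g-2)$ or $\Hyp(g-1,g-1)$ has $\lambda_g>0$.
\end{theorem}

Much is known about these components. The sum $\lambda_1+\dots+\lambda_g$ does not depend on $\mu$, by Eskin, Kontsevich and Zorich \cite{ekz}. Over Teichm\"uller curves, Yu and Zuo \cite{yz} computed the Harder--Narasimhan filtration of the Hodge bundle. This excludes flat unitary summands, and by \cite{ekmz} it bounds the partial sums $\lambda_1+\dots+\lambda_k$ from below. For $\lambda_g$, however, these results give only an upper bound. Apisa \cite{ap1,ap2} proved that for $g>2$ every orbit is closed, dense, or contained in a locus of branched covers, which does not determine the exponents. Finally, Forni's criterion fails for some square-tiled surfaces in $\Hyp(2g-2)$ for every even $g\geq4$ (Example \ref{noforni}).

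Theorem \ref{thmA} follows from Filip's theorem and the next result.

\begin{theorem}\label{thmB}
(See Theorem \ref{structure}.) Let $\cM$ be an orbit closure in a hyperelliptic component, and let $\fg\subset\mathfrak{sp}(H)$ be the Lie algebra of the Zariski closure of its monodromy on $H=H_1(C,\R)$. Then $\fg$ has no compact factor, and $H$ is a direct sum of pairwise non-isomorphic, absolutely irreducible representations of $\fg$. On each summand $W$, the image of $\fg$ is either $\mathfrak{sp}(W)$, or $\mathfrak{so}(m,2)$ in a spin representation with $m\geq9$.
\end{theorem}

The spin representations have no zero exponents. We do not decide whether they actually occur in hyperelliptic components, although they cannot for $g\leq16$.

There are two steps in the proof of Theorem \ref{thmB}. The first is global. We find a complete family of curves $y^2=f(x)$ with monodromy algebra $\fg$ in which $f$ never has a triple root. We then show that the Hodge structures of such a family have no flat infinitesimal symmetries. This disposes of compact factors and of representations of complex or quaternionic type. The argument uses the tautological twisted cohomology class studied by Morita \cite{mo}. It is a topological counterpart of the vanishing of the modified diagonal cycle of a hyperelliptic curve \cite{gs} and of Zhang's formula for its height \cite{zh}.

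One source of zero exponents survives the first step, namely the middle exterior powers of $\mathfrak{su}(2k-1,1)$. The second step removes it by a local computation on the kernel of the second fundamental form. The Kodaira--Spencer class of a Teichm\"uller disc is represented by a rational vector field, that is, by a sum of higher Schiffer variations, and we compare its poles with the order of vanishing of the abelian differential at infinity.

The paper is organized in five further sections. Section \ref{prelim} fixes the notation and states the results we quote. Section \ref{triple} constructs the complete family. Sections \ref{flat} and \ref{kernel} contain the global and the local step. In Section \ref{final} we prove Theorems \ref{thmA} and \ref{thmB} and give some consequences and examples.

\section{Hyperelliptic components and monodromy}\label{prelim}

In this section we describe the hyperelliptic components by polynomials and collect the facts on monodromy that will be needed.

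Let $n\in\{2g+1,2g+2\}$. Set $\A=\{(e_1,\dots,e_n)\in\C^n:\sum e_i=0\}$, and let $\A^0$ be the open subset where the $e_i$ are distinct. To a point of $\A$ we attach the polynomial $f=\prod(x-e_i)$. Over $\A^0$ we have the family of smooth projective curves with differentials
$$C_f:\ y^2=f(x),\qquad \omega_f=\frac{dx}{y}.$$
Denote by $\sigma$ the hyperelliptic involution and by $\Sigma\subset C_f$ the set of points over $x=\infty$, which is the zero set of $\omega_f$. This family makes $\A^0$ a finite orbifold cover of $\Hyp(2g-2)$ if $n$ is odd, and of $\Hyp(g-1,g-1)$ if $n$ is even (see \cite{kz}). The class $[\omega_f]\in H^1(C_f,\Sigma;\C)$ gives local coordinates on $\A^0$, the period coordinates.

By \cite{em,emm}, every ergodic $SL_2(\R)$-invariant probability measure is the affine measure of a $GL_2^+(\R)$-orbit closure $\cM$, and $\cM$ is an immersed suborbifold defined in period coordinates by real linear equations. By \cite{fi1}, $\cM$ is algebraic. We denote by $M$ the normalization of an irreducible component of the preimage of $\cM$ in $\A^0$. It is smooth, and its image is a cone. We denote by $\overline M$ the closure of this image in $\A$.

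Let $H$ be the local system with fibre $H_1(C_f,\R)$ and intersection form $\langle\,,\rangle$. We identify it with $H^1(C_f,\R)$ by duality. Let $J$ be the complex structure that a fibre of $H$ carries as the tangent space of the Jacobian. The Hodge metric is $\langle a,Jb\rangle$. Let $\fg\subset\mathfrak{sp}(H)$ be the Lie algebra of the Zariski closure of the monodromy over $M$. It is unchanged by passing to finite covers.

The algebra $\fg$ is semisimple \cite[4.2.9]{de}, and at every point it is normalized by $J$ \cite{an}. We will also use the theorem of the fixed part \cite[4.1.2]{de}: over a smooth algebraic base, the Hodge components of a global flat section of $End(H)$ are flat.

\begin{theorem}\label{filip}
(\cite[Theorems 1.1, 1.2]{fi2}) Let $W\subset H$ be an irreducible real representation of $\fg$. The image of $\fg$ in $End(W)$ has at most one non-compact simple factor. That factor, with the complex representation through which it acts, is one of the following:
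\begin{enumerate}
\item $\mathfrak{su}(p,q)$ in the standard representation, or $\mathfrak{su}(p,1)$ in an exterior power of it;
\item $\mathfrak{so}^*(2m)$ in the standard representation;
\item $\mathfrak{sp}(2m,\R)$ in the standard representation;
\item $\mathfrak{so}(m,2)$ in a spin representation.
\end{enumerate}
In cases (3) and (4), the Kontsevich--Zorich cocycle has no zero exponent on $W$.
\end{theorem}

\section{Triple roots and complete families}\label{triple}

In this section we show that $\fg$ can be computed on a complete family in which at most two roots come together at any point. The first lemma is close to Benirschke's description of the boundary of a linear subvariety \cite{be}. We give a direct proof.

\begin{lemma}\label{codim}
The locus $Z\subset\overline M$ where $f$ has a root of multiplicity at least $3$ has codimension at least $2$.
\end{lemma}

\begin{proof}
Set $d=\dim M$ and assume that $Z$ has a component of dimension $d-1$. Take a general point of a divisor lying over it in the normalization of $\overline M$. Near this point there are coordinates $(s,z)\in\Delta\times\Delta^{d-1}$ such that $M=\{s\neq0\}$ and
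$$f_{0,z}=\prod_i\,(x-c_i(z))^{m_i},\qquad m_1\geq3,$$
where the $c_i(z)$ are distinct and $z\mapsto(c_i(z))$ is an immersion.

Choose small disjoint discs around the points $c_i(0)$, and shrink the neighbourhood so that they contain all the roots of $f_{s,z}$. Let $Y$ be the part of the curve lying over the complement of these discs in $\PP^1$. Let $r:H^1(C_f,\Sigma)\to H^1(Y,\Sigma)$ be the restriction. The function $\pi(s,z)=r[\omega_{f_{s,z}}]$ extends holomorphically across $s=0$.

We claim that $z\mapsto\pi(0,z)$ is an immersion. Suppose that a tangent vector $(\dot c_i)$ lies in the kernel of the differential. Then
$$\frac12\sum_i\frac{m_i\dot c_i}{x-c_i}\,\frac{dx}{y}=dh$$
on $Y$, with $h_{|\Sigma}=0$. The function $h$ extends meromorphically to the normalization of $y^2=f_{0,z}$. It is anti-invariant, because every component of $Y$ meets $\Sigma$. So $hy$ is a rational function of $x$. Near $c_i$ we have $h=O(|x-c_i|^{-m_i/2})$, hence $hy$ is a polynomial. Since $\sum m_i\dot c_i=0$, we have $h=O(|x|^{-1-n/2})$ at infinity. Therefore $hy=0$ and all the $\dot c_i$ vanish, proving the claim.

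On the region $s\notin\R_{\leq0}$, the class $[\omega_f]$ lies in $T\otimes\C$ for a fixed real subspace $T\subset H^1(C_f,\Sigma;\R)$ of dimension $d$. Thus $\pi(0,z)\in r(T)\otimes\C$, and the claim gives $\dim(T\cap\ker r)\leq1$. Now let $z=0$ and $s\to0^+$. Since $\pi$ is bounded, $[\omega_f]$ is the sum of a bounded class and a complex multiple of a fixed real class. A real class has zero cup product with itself, so
$$\Area(\omega_f)=\frac i2\int\omega_f\wedge\overline\omega_f=O(1+\|\omega_f\|),$$
where $\|\cdot\|$ is a flat norm on absolute cohomology. The area is the square of the Hodge norm, up to a constant. Hence Schmid's norm estimates \cite[\S6]{sc} give
$$\|\omega_f\|=O\big(|\log s|^k\Area(\omega_f)^{1/2}\big)$$
for some $k$. It follows that $\Area(\omega_f)=O(|\log s|^{2k})$.

On the other hand, $f_{s,0}=O(s)$ on the disc $|x-c_1(0)|\leq s^{1/3}$. Integrating $1/|f|$ over this disc shows that the area is at least a constant times $s^{-1/3}$. This is a contradiction.
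\end{proof}

By a \emph{nodal family} we mean the following data: a smooth connected projective curve $B$, a line bundle $L$ on $B$ of positive degree, and distinct sections $e_1,\dots,e_n\in H^0(B,L^{\otimes2})$, no three of which agree at any point. The equation $y^2=\prod(x-e_i)$, with $x\in L^{\otimes 2}$ and $y\in L^{\otimes n}$, defines a family of projective curves $X\to B$. We denote by $B^0$ the open set over which it is smooth. Notice that $B^0\neq B$, and that a finite base change of a nodal family is a nodal family.

\begin{lemma}\label{family}
There is a nodal family with monodromy Lie algebra $\fg$.
\end{lemma}

\begin{proof}
By Lemma \ref{codim}, a general one-dimensional linear section $B_1$ of $\PP\overline M\subset\PP\A$ does not meet $\PP Z$. Let $U$ be the smooth locus of $\PP\overline M\cap\PP\A^0$. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, 5.1]{gm}, $B_1$ is irreducible and $\pi_1(B_1\cap U)\to\pi_1(U)$ is surjective. The same then holds for the punctured cones over these varieties. The cone over $U$ is Zariski open in $M$, so the cone over $B_1\cap U$ has the same monodromy group as $M$.

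Let $B$ be a finite cover of the normalization of $B_1$ on which $\mathcal O(1)$ has a square root $L$. The coordinates $e_i$ define a nodal family over $B$. On the complement of the zero section in $L^{-1}$, this family is the pullback of the family over the cone, under a finite map. Hence its monodromy group has finite index in that of $M$.
\end{proof}

\section{Flat symmetries of nodal families}\label{flat}

Fix a nodal family $X\to B$. The goal of this section is the following theorem.

\begin{theorem}\label{nosym}
Let $\mathfrak a\subset\mathfrak{sp}(H)$ be a real local subsystem over $B^0$ whose elements commute with $J$ at every point. Then $\mathfrak a=0$.
\end{theorem}

Assume that $\mathfrak a\neq0$. The elements of $\mathfrak a$ are skew for the Hodge metric, so the flat form $-\tr(TT')$ is positive definite on $\mathfrak a$. Take a local orthonormal basis $T_\alpha$, and set $\beta_\alpha(a,b)=\langle T_\alpha a,b\rangle$. These bilinear forms are symmetric. Define
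$$S=-\sum_\alpha T_\alpha^2,\qquad
R(a\wedge b,c\wedge d)=\sum_\alpha\big(\beta_\alpha(a,c)\beta_\alpha(b,d)-\beta_\alpha(a,d)\beta_\alpha(b,c)\big).$$
Neither expression depends on the basis. So $R$ is a flat symmetric form on $\Lambda^2H$, and $S$ is a nonzero flat endomorphism, commuting with $J$ and positive semidefinite for the Hodge metric. Let $\Omega=\sum a_i\wedge b_i$, where $\{a_i,b_i\}$ is a symplectic basis. Then
\begin{equation}\label{contraction}
R(a\wedge b,\Omega)=\sum_\alpha\langle T_\alpha a,T_\alpha b\rangle=\langle Sa,b\rangle,
\qquad R(\Omega,\Omega)=\tfrac12\tr S>0 .
\end{equation}

For an $H$-valued $1$-form $u$, denote by $u^{[2]}$ the $\Lambda^2H$-valued $2$-form $(v,v')\mapsto u(v)\wedge u(v')$. We extend $R$ to differential forms by the wedge product. Since the $\beta_\alpha$ are symmetric, while $1$-forms anticommute,
\begin{equation}\label{bianchi}
R(u^{[2]},u^{[2]})=0 .
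\end{equation}
A closed $H$-valued $1$-form $u$ on a smooth fibre $C$ is called \emph{tautological} if $\int_cu=c$ for every $c\in H$. In that case $\int_Cu^{[2]}=\Omega$. Throughout, $\sigma$ acts on forms by pullback and trivially on the coefficients.

Let $B'$ be the complement in $B$ of small open discs around the points of $B\setminus B^0$. Its preimage $X'$ is a compact oriented $4$-manifold with boundary. The divisor at infinity $\Sigma\subset X$ avoids the nodes. For $n$ odd it is a section with self-intersection $-\deg L$. For $n$ even it consists of two disjoint sections $p_\pm$, each with self-intersection $-2\deg L$. Let $\tau$ be a $\sigma$-invariant Thom form of $\Sigma$, divided by $2$ if $n$ is even. Over slightly larger discs than those removed, we take $\tau$ to be pulled back from the fibre, in a trivialization of a neighbourhood of $\Sigma$. Then
\begin{equation}\label{thom}
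\int_C\tau=1,\qquad\int_{X'}\tau\wedge\tau<0 .
\end{equation}

We first show that the singular fibres make no contribution.

\begin{lemma}\label{local}
Let $P$ be a component of $\partial X'$. There is a closed anti-invariant $H$-valued $1$-form $u$ on $P$, tautological on the fibres and zero on the support of $\tau$, and there is a $\Lambda^2H$-valued $1$-form $\psi$ on $P$, such that
$$d\psi=u^{[2]}-\Omega\,\tau,\qquad\int_PR(\psi,d\psi)=0 .$$
\end{lemma}

\begin{proof}
Each double root gives a vanishing cycle $\gamma\subset C$. It has an annular neighbourhood $A_\gamma=[-3,3]\times\R/\mathbb Z$, away from the support of $\tau$, on which $\sigma(r,\theta)=(-r,-\theta)$. The manifold $P$ is, $\sigma$-equivariantly, the mapping torus of a multitwist $\phi$. Outside the annuli $\phi$ is the identity, and on $A_\gamma$ it is
$$\phi(r,\theta)=(r,\theta+\ell_\gamma(r)).$$
Here $\ell'_\gamma$ is even and supported in $(-1,1)$, and $\ell_\gamma$ goes from $0$ to an integer $n_\gamma>0$. Let $C'$ be the complement in $C$ of the subannuli $|r|\leq1$. It is a double cover of a sphere with holes. So it is either connected, or has two components exchanged by $\sigma$.

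Set $\eta_\gamma=\ell'_\gamma\,dr$. On homology $\phi_*=1+N$, where $Nc=\sum_\gamma(\int_c\eta_\gamma)\gamma$ and $N^2=0$. All the twists have the same sense, so $\langle Nc,c\rangle=\pm\sum n_\gamma\langle c,\gamma\rangle^2$. It follows that the image of $N$ is the span of the vanishing cycles. Choose $\delta_\gamma\in H$ with $N\delta_\gamma=\gamma$.

The linear map $c\mapsto c-\sum(\int_c\eta_\gamma)\delta_\gamma$ takes values in $\ker N$. Represent it by a closed $(\ker N)$-valued form $u_1$ which equals $\gamma\,d\theta$ on each $A_\gamma$ and vanishes on the support of $\tau$. Replacing $u_1$ by $\frac12(u_1-\sigma^*u_1)$, we may assume it is anti-invariant. Then
$$u=u_1+\sum_\gamma\delta_\gamma\,\eta_\gamma$$
is tautological and anti-invariant. Moreover $\phi^*u=u+\sum\gamma\,\eta_\gamma=(1+N)u$. Hence $u$ descends to a closed form on $P$ with values in the local system $H$.

On $A_\gamma$ we have $u^{[2]}=w_\gamma\,\eta_\gamma\wedge d\theta$, where $w_\gamma=\delta_\gamma\wedge\gamma$ is invariant under the monodromy. We move this form into $C'$. Choose an even function $\rho$, supported in $1<|r|<2$, with integral $n_\gamma$. Set
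$$k(r)=\int_{-3}^r(\ell_\gamma'-\rho),\qquad m(r)=\int_{-3}^rk'\ell_\gamma .$$
Both functions have compact support in $(-3,3)$, because $k'$ is even with integral zero and $\ell_\gamma-n_\gamma/2$ is odd. Write $P$ as the quotient of $C\times\R$ by $(p,t)\mapsto(\phi(p),t-1)$. Then $\vartheta=\theta+t\ell_\gamma(r)$ is a well defined angle on the mapping torus of $A_\gamma$. The form $\psi_\gamma=k\,d\vartheta-m\,dt$ extends by zero to $P$ and satisfies
$$d\psi_\gamma=(\ell_\gamma'-\rho)\,dr\wedge d\theta .$$

Consequently $u^{[2]}-\Omega\tau-\sum w_\gamma\,d\psi_\gamma$ is supported in $C'\times S^1$. It is the pullback of a compactly supported, $\sigma$-invariant $2$-form on $C'$, with values in the monodromy invariants of $\Lambda^2H$. The integral of this $2$-form over $C'$ is $\Omega-\Omega=0$. By $\sigma$-invariance, its integral over each component of $C'$ is also zero. So it equals $d\psi'$, with $\psi'$ compactly supported on $C'$ and with values in the same invariants. Set $\psi=\psi'+\sum w_\gamma\psi_\gamma$. By Stokes' theorem,
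$$\int_PR(\psi,d\psi)=\int_PR(\psi',d\psi')+2\sum_\gamma\int_PR(\psi',w_\gamma\,d\psi_\gamma)+\sum_\gamma R(w_\gamma,w_\gamma)\int_P\psi_\gamma\wedge d\psi_\gamma .$$
In the first two terms the integrands are $3$-forms pulled back from the surface $C'$, so they vanish.

It remains to see that $R(w_\gamma,w_\gamma)=0$. The monodromy $1+N$ acts on $\mathfrak a$ by a transformation which is both unipotent and orthogonal, hence trivially. Therefore $\beta_\alpha(Na,b)=-\beta_\alpha(a,Nb)$. As $\beta_\alpha$ is symmetric, we get
$$\beta_\alpha(\gamma,\delta_\gamma)=\beta_\alpha(N\delta_\gamma,\delta_\gamma)=0,\qquad
\beta_\alpha(\gamma,\gamma)=-\beta_\alpha(\delta_\gamma,N\gamma)=0 .$$
By the definition of $R$, this gives $R(w_\gamma,w_\gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nosym}]
As a bundle of real tori, the relative Jacobian over $B^0$ is $H/H_{\mathbb Z}$, so it carries a canonical closed $H$-valued $1$-form. Let $u$ be one half of its pullback under $p\mapsto p-\sigma(p)$. Then $u$ is closed, anti-invariant and tautological on the fibres.

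The involution $\sigma$ acts by $-1$ on $H^1(C)$, and by $+1$ on $H^0(C)$ and $H^2(C)$. Also, $B'$ has the homotopy type of a graph. So the Leray spectral sequence shows that anti-invariant classes of degree $1$, and invariant classes of degree $2$, are determined by their restriction to a fibre. This holds on $X'$ and on each component of $\partial X'$, with coefficients in any real local system coming from the base.

Thus, after adding an exact anti-invariant form, we may assume that on a collar of $\partial X'$ the form $u$ is the pullback of the one in Lemma \ref{local}. Moreover the form
$$\Theta=u^{[2]}-\Omega\,\tau$$
is closed, invariant and has integral zero on the fibres. So $\Theta=d\Psi$ on $X'$. On each boundary component $P$ the form $\Psi-\psi$ is closed, and therefore
$$\int_{X'}R(\Theta,\Theta)=\sum_P\int_PR(\Psi,d\psi)=\sum_P\int_PR(\psi,d\psi)=0 .$$
Expanding the left hand side and using \eqref{bianchi}, we obtain
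\begin{equation}\label{identity}
R(\Omega,\Omega)\int_{X'}\tau\wedge\tau=2\int_{X'}R(u^{[2]},\Omega)\wedge\tau=2\int_{B'}R(\nu^{[2]},\Omega).
\end{equation}
Here $\nu$ is the restriction of $u$ to a section contained in $\Sigma$. For $n$ even, the two choices differ by a sign. The second equality is the defining property of the Thom form, and it applies because $u$ vanishes on the support of $\tau$ near the boundary.

By \eqref{contraction} and \eqref{thom}, the left hand side of \eqref{identity} is negative. If $n$ is odd, $\sigma$ fixes $\Sigma$ pointwise, so $\nu=0$ and we have a contradiction.

Let $n$ be even. Then $\nu$ is a closed form with compact support on $B^0$. Its class lies in $H^1(B,j_*H)\subset H^1(B^0,H)$, where $j:B^0\to B$ is the inclusion, and it is one half of the class of the normal function $p_+-p_-$. By Zucker \cite[\S7, \S9]{zu}, $H^1(B,j_*H)$ is the $L^2$-cohomology of $H$, its Hodge decomposition is given by harmonic forms, and the class of a normal function is a Hodge class. This means that the harmonic representative $\nu_0$ of $[\nu]$ is complex linear as a map $TB^0\to(H,J)$. By \eqref{contraction}, for every tangent vector $v$,
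$$R(\nu_0^{[2]},\Omega)(v,iv)=\langle S\nu_0(v),J\nu_0(v)\rangle\geq0 .$$
The last integral in \eqref{identity} depends only on the $L^2$-class of $\nu$. So it is non-negative, and again we have a contradiction.
\end{proof}

\section{The kernel of the second fundamental form}\label{kernel}

In this section we work on a Teichm\"uller disc. Fix a point of $\A^0$, with differential $\omega$. For $t$ in a small disc around $i$, let $f=f(x,t)$ be the holomorphic family in $\A^0$ determined by
\begin{equation}\label{disc}
[\omega_f]=\mathrm{Re}\,[\omega]+t\,\mathrm{Im}\,[\omega]\in H^1(C,\Sigma;\C).
\end{equation}
If the initial point comes from $M$, the whole family lifts to $M$.

Let $V$ be the Hodge bundle of the family, and let $\nabla$ be the Gauss--Manin derivative with respect to $t$. The second fundamental form of $V$ is the map $V\to H_\C/V$ induced by $\nabla$. We denote its kernel by $K$. We have $K\neq V$, because $\nabla\omega_f$ is a nonzero real class. We will freely replace the disc by smaller discs inside it, so that all ranks, degrees and multiplicities below are constant.

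\begin{theorem}\label{injective}
If $K$ has rank at least $2$, then no nonzero holomorphic section $\kappa$ of $K$ satisfies $\nabla\kappa\in K$.
\end{theorem}

We first find a single vector field which computes $\nabla$ on all of $K$.

\begin{lemma}\label{field}
Assume that $K$ has rank at least $2$. There is a rational function $v=p/q$ of $x$, in lowest terms and depending holomorphically on $t$, with the following properties.
\begin{enumerate}
\item For $D=\partial_t+v\,\partial_x$ and every section $\kappa$ of $K$, the Lie derivative of the relative form $\kappa$ is $\mathcal L_D\kappa=\nabla\kappa$.
\item Set $j=\max(1,\deg p-\deg q)$. For every nonzero $a\,dx/y\in K$,
$$j+\deg a\leq\lfloor n/2\rfloor,\qquad j+\deg q\leq\lfloor n/2\rfloor-1 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa=a\,dx/y$ be a nonzero section of $K$, so $\deg a\leq g-1$. The form $\partial_t(a/y)\,dx$ is cohomologous to the holomorphic form $\nabla\kappa$. It has at most double poles at the finite Weierstrass points and no other poles. Hence
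\begin{equation}\label{exact}
\partial_t(a/y)\,dx=\nabla\kappa+d(c/y)
\end{equation}
for a unique polynomial $c$, of degree at most $\lfloor n/2\rfloor$. Comparing polar parts gives $a\,\partial_tf\equiv c\,\partial_xf$ modulo $f$.

If $(\tilde a,\tilde c)$ is the pair attached to another section of $K$, then $f$ divides $a\tilde c-\tilde ac$. This polynomial has degree at most $2g<n$, so it is zero. Therefore $v=-c/a$ does not depend on $\kappa$, and (1) is a restatement of \eqref{exact}.

We have $a=qb$ and $c=-pb$ for some polynomial $b$. So the first inequality in (2) follows from the bounds on $\deg a$ and $\deg c$. Since $K$ has rank at least $2$, some element of $K$ has $\deg b\geq1$, and this gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{injective}]
Assume that $\kappa=a\,dx/y\neq0$ and $\nabla\kappa$ are both sections of $K$. By Lemma \ref{field}, the forms $\kappa$, $\mathcal L_D\kappa$ and $\mathcal L_D^2\kappa$ are holomorphic.

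On the total space of the family consider the multivalued holomorphic function
$$z(Q,t)=\frac12\int_{\sigma(Q)}^Q\omega_f .$$
By \eqref{disc}, its branches differ by affine functions of $t$, and its values on $\Sigma$ are affine functions of $t$. Since $Dt=1$, the function
$$h=D^2z$$
is single-valued, meromorphic and anti-invariant. We will study the invariant form $h\kappa$.

\emph{Behaviour at infinity.} Up to an affine function of $t$, $z$ is $x^{1-n/2}$ times a power series in $1/x$ with nonzero constant term. Therefore
\begin{equation}\label{growth}
h=O(|x|^{2j-1-n/2}).
\end{equation}
If $j\geq2$, the coefficient of $x^{2j-1-n/2}$ in $h$ is a nonzero multiple of $(1-n/2)(j-n/2)$. Since $j<n/2$, we have $h\neq0$ in that case.

\emph{Behaviour at finite points.} The poles of $D$ at finite distance lie over the roots of $qf$. Let $x_0(t)$ be such a root, and let $e\geq0$ be its multiplicity in $q$. If $x_0$ is not a root of $f$, set $s=x-x_0$. If it is, set $s=\sqrt{x-x_0}$. In the coordinates $(s,t)$ we have $D=\partial_t+\xi\,\partial_s$, where respectively
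$$\xi=v-\dot x_0,\qquad \xi=\frac{v-\dot x_0}{2s}.$$
Let $m$ be the order of the pole of $\xi$ at $s=0$. Then $m=e$ in the first case, and $m\leq2e+1$ in the second.

Suppose $m\geq1$. Since $\omega_f$ has no zero at finite distance, $\partial_sz\neq0$. Hence $h$ has a pole of order exactly $2m+1$, coming from the term $\xi\,\partial_s\xi\,\partial_sz$. Since $\mathcal L_D\kappa$ is holomorphic, $\kappa$ vanishes to order at least $m$. So $h\kappa$ has a pole of order at most $m+1$.

We claim that this pole has no residue. For a function $F$ and a relative $1$-form $\alpha$ with poles only along $s=0$, we have
$$\frac{d}{dt}\Res(F\alpha)=\Res(DF\cdot\alpha)+\Res(F\,\mathcal L_D\alpha).$$
Taking $F=z$, with $\alpha=\kappa$ and then $\alpha=\mathcal L_D\kappa$, we get $\Res(Dz\cdot\kappa)=\Res(Dz\cdot\mathcal L_D\kappa)=0$. Taking now $F=Dz$ and $\alpha=\kappa$, we get $\Res(h\kappa)=0$.

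\emph{Conclusion.} The form $h\kappa$ descends to a rational form on $\PP^1$ without residues. Notice that $2j+\deg a-n<0$ by Lemma \ref{field}. So by \eqref{growth} we can write
$$h\kappa=d\Phi,\qquad\Phi=O(|x|^{2j+\deg a-n}),$$
where $\Phi$ is a rational function of $x$. At $x_0$ it has a pole of order at most $m$ in $s$, hence of order at most $e$ in $x$. Thus $q\Phi$ is a polynomial. By Lemma \ref{field},
$$\deg q+2j+\deg a-n\leq2\lfloor n/2\rfloor-1-n<0 .$$
Hence $q\Phi$ vanishes at infinity, so $\Phi=0$ and $h=0$.

By the analysis at finite points, $\xi$ then has no poles. This means that $v$ is a polynomial and that $\dot e_i=v(e_i)$ for every root $e_i$ of $f$. By the analysis at infinity, $\deg v\leq1$. So the roots of $f$ move by affine transformations of the line, and the family of curves is trivial. This contradicts $K\neq V$.
\end{proof}

\section{Lyapunov exponents}\label{final}

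We now combine the two preceding sections. Let $\cM$ be an orbit closure in $\Hyp(2g-2)$ or $\Hyp(g-1,g-1)$, with monodromy Lie algebra $\fg$.

\begin{lemma}\label{centralizer}
The algebra $\fg$ has no compact factor, it contains $J$ at every point of $M$, and the algebra $End_\fg(H)$ is a product of copies of $\R$.
\end{lemma}

\begin{proof}
Take the nodal family of Lemma \ref{family}. After a finite base change, we may assume that the Zariski closure of its monodromy group is connected. An element of $\mathfrak{sp}(H)$ is skew for the Hodge metric if it commutes with $J$, and symmetric if it anticommutes with $J$. A subalgebra normalized by $J$ is the sum of its skew part and its symmetric part.

Let $\mathfrak c$ be the sum of the compact factors of $\fg$. It is a local subsystem of $\mathfrak{sp}(H)$, normalized by $J$. Its elements have imaginary eigenvalues, so its symmetric part is zero. By Theorem \ref{nosym}, $\mathfrak c=0$.

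Let $\mathfrak z$ be the centralizer of $\fg$ in $\mathfrak{sp}(H)$. It is normalized by $J$ and consists of global flat sections. By the theorem of the fixed part, its skew part is a local subsystem, hence it is zero by Theorem \ref{nosym}. So any $T\in\mathfrak z$ is symmetric. Then $JT=\frac12[J,T]$ lies in $\mathfrak z$, and so does $[T,JT]=-2JT^2$. The latter is skew, so $T^2=0$ and $T=0$. Thus $\mathfrak z=0$.

At any point of $M$, $J$ induces a derivation of the semisimple algebra $\fg$. Hence $J\in\fg+\mathfrak z=\fg$.

Finally, $End_\fg(H)$ is stable under taking adjoints for $\langle\,,\rangle$. Since $\mathfrak z=0$, all its elements are self-adjoint. They commute with $J\in\fg$, so they are symmetric for the Hodge metric. An algebra of symmetric operators is commutative and diagonalizable over $\R$.
\end{proof}

\begin{theorem}\label{structure}
The algebra $\fg$ has no compact factor, and $H$ is a direct sum of pairwise non-isomorphic, absolutely irreducible representations of $\fg$. On each summand $W$, the image of $\fg$ is either $\mathfrak{sp}(W)$, or $\mathfrak{so}(m,2)$ in a spin representation with $m\geq9$.
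\end{theorem}

\begin{proof}
The first sentence follows from Lemma \ref{centralizer}. Each summand $W$ is stable under $J\in\fg$, so $\fg$ acts non-trivially on $W$, and $W_\C$ is an irreducible symplectic representation. As there are no compact factors, $W_\C$ is one of the representations listed in Theorem \ref{filip}.

The standard representation of $\mathfrak{so}^*(2m)$ is orthogonal, so it does not occur. A spin representation of $\mathfrak{so}(m,2)$ is symplectic only for $m\equiv1,2,3\pmod 8$, and for $m\leq3$ its image is $\mathfrak{sp}(W)$. In case (1) of Theorem \ref{filip}, the only symplectic representations are $\Lambda^kE$, where $E=\C^{2k}$ is the standard representation of $\mathfrak{su}(2k-1,1)$ and $k$ is odd. For $k=1$ we get $\mathfrak{sp}(W)$ again. So we must exclude $W_\C=\Lambda^kE$ with $k\geq3$.

Restrict to a Teichm\"uller disc in $M$, as in Section \ref{kernel}, and trivialize the local system. At each point $J$ spans the centre of a maximal compact subalgebra of $\mathfrak{su}(2k-1,1)$. So it splits $E$ into a line $E_1$ and a hyperplane $E_2$, and its eigenspaces on $\Lambda^kE$ are $E_1\wedge\Lambda^{k-1}E_2$ and $\Lambda^kE_2$. Replacing $E$ by its dual exchanges these two descriptions. We may therefore assume that
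$$V\cap W_\C=\{\kappa\in\Lambda^kE:\ \varepsilon(t)\wedge\kappa=0\}$$
for a nonzero vector $\varepsilon(t)\in E$. This subspace determines the line $\C\varepsilon(t)$, so $\varepsilon$ can be chosen holomorphic. Differentiating the equation $\varepsilon\wedge\kappa=0$, we find
$$K\cap W_\C=\{\kappa\in\Lambda^kE:\ \varepsilon\wedge\kappa=\varepsilon'\wedge\kappa=0\}.$$
In particular $K$ has rank at least $\binom{2k-2}{k-2}\geq2$.

Since $k\geq3$, on a smaller disc there is a holomorphic subbundle of $E$ of rank $k$ containing $\varepsilon$, $\varepsilon'$ and $\varepsilon''$. Let $\kappa$ be a generator of its top exterior power. Then $\kappa\in K$, and
$$\varepsilon\wedge\nabla\kappa=-\varepsilon'\wedge\kappa=0,\qquad\varepsilon'\wedge\nabla\kappa=-\varepsilon''\wedge\kappa=0 .$$
So $\nabla\kappa\in K$, contradicting Theorem \ref{injective}.
\end{proof}

\begin{theorem}\label{main}
Let $g\geq2$. Every ergodic $SL_2(\R)$-invariant probability measure on $\Hyp(2g-2)$ or $\Hyp(g-1,g-1)$ has $\lambda_g>0$.
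\end{theorem}

\begin{proof}
The measure is the affine measure of an orbit closure $\cM$. Passing to a finite cover does not change the exponents, and on a suitable one the summands in Theorem \ref{structure} are flat subbundles. Each of them falls under case (3) or (4) of Theorem \ref{filip}, so none has a zero exponent.
\end{proof}

\begin{corollary}
Let $(C,\omega)$ be any translation surface in a hyperelliptic component, and let $\cM$ be its orbit closure.
\begin{enumerate}
\item For almost every $\theta$, the Lyapunov exponents of the Kontsevich--Zorich cocycle along the Teichm\"uller ray of $(C,e^{i\theta}\omega)$ exist and are all nonzero.
\item The endomorphism algebra of the Jacobian of a very general point of $\cM$ is a product of totally real fields. In particular no isogeny factor is repeated.
\item If $g\leq16$, the image of $\fg$ on every irreducible summand $W$ is $\mathfrak{sp}(W)$.
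\end{enumerate}
\end{corollary}

\begin{proof}
By Chaika and Eskin \cite{ce}, in almost every direction the exponents exist and equal those of $\cM$. This gives (1). At a very general point the endomorphisms commute with a finite index subgroup of the monodromy group. So they lie in $End_\fg(H)$, and (2) follows from Lemma \ref{centralizer}. For (3), a spin summand has dimension at least $32$. There is always another summand, since the projection of the tangent space of $\cM$ to $H$ has full symplectic monodromy \cite[Corollary 1.3]{fi2}.
\end{proof}

We end with two examples. The first shows that Theorem \ref{main} cannot be obtained from Forni's criterion.

\begin{example}\label{noforni}
Let $g\geq4$ be even, and set $d=2g-1$. Colour the edges of a path on $d$ vertices by $1,2,3,1,2,3$, and from then on alternately by $1,2$. Each colour occurs an even number of times, so it defines an involution in the alternating group $A_d$. The product of the three involutions is a $d$-cycle. Let $F$ be a monic polynomial of degree $d$ with this monodromy, and let $c_1,c_2,c_3$ be its critical values. Then $d^2\prod(F-c_i)=(F')^2f$, with $f$ squarefree of degree $2g+1$.

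The curve $y^2=f$, with the form $dx/y$, is a translation cover of a torus of degree $d$, totally ramified over one point and with monodromy in $A_d$. Its orbit contains a square-tiled surface in $\Hyp(2g-2)$. In any periodic direction, the cylinders correspond to the cycles of an element of $A_d$, so their number is odd. In the minimal stratum this number is at most $g$, hence here it is at most $g-1$. So the core curves never span a Lagrangian subspace.
\end{example}

The second example, an instance of the mechanism described in \cite{fmz,myz}, shows that the theorem does not extend to all components of the minimal strata.

\begin{example}
Take seven squares indexed by $\mathbb Z/7$, where the right neighbour of $i$ is $i+1$ and the upper neighbour is $2i$. The commutator of these permutations is a $7$-cycle, so the surface lies in $\mathcal H(6)$. The two permutations generate a group of order $21$, whose commutant on the rational functions on $\mathbb Z/7$ with sum zero is $\mathbb Q(\sqrt{-7})$. This field acts on the six-dimensional complement of the cohomology of the torus, and the action is flat on a finite cover of the orbit. Its eigenspaces carry invariant Hermitian forms of signature $(p,q)$ with $p+q=3$. Since $p\neq q$, there are zero exponents by \cite{fmz}.
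\end{example}

\end{document}
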